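# The price of anarchy of Nash flows over time is unbounded

Claude

*Autonomous unpublished manuscript*

**Abstract.** A given volume of traffic enters a network of Vickrey queues at one source, at a constant rate, and travels selfishly to one sink. It has been conjectured that the equilibrium makespan is at most $e/(e-1)$ times the optimal makespan, and it has been open whether any constant bound holds. We show that none does. On acyclic networks with $m$ edges of unit capacity, the ratio can be $\Omega(\sqrt{\log m})$, both for the makespan and for the average arrival time. We also show that the makespan ratio is $O(\log m)$ on every unit-capacity network.

## 1. Introduction

An instance consists of a directed graph with source $s$ and sink $t$, capacities $\nu_e>0$, transit times $\tau_e\ge0$, an inflow rate $u>0$ and a volume $M>0$. Every node is reachable from $s$, and no cycle has zero transit time. Flow appears at $s$ at rate $u$ during $[0,M/u]$.

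If $F_e$ is the cumulative inflow of edge $e$, its queue at time $\vartheta$ is
$$q_e(\vartheta)=\max_{0\le\zeta\le\vartheta}\big[F_e(\vartheta)-F_e(\zeta)-\nu_e(\vartheta-\zeta)\big].$$
A particle entering $e$ at time $\vartheta$ leaves at time $\vartheta+q_e(\vartheta)/\nu_e+\tau_e$, which is nondecreasing in $\vartheta$. This is Vickrey's model [15].

In a *Nash flow over time*, or *equilibrium*, almost every particle takes a path on which it reaches $t$ as early as possible. Equilibria exist, and their arrival times are unique [3, 14]. The *makespan* is the time at which the last particle arrives. We write $\mathrm{EQ}$ for the equilibrium makespan and $\mathrm{OPT}$ for the smallest makespan of any routing.

Graf, Harks and Schwarz [8] proved that, with one source and one sink, tolls can implement every system optimal flow. We address the question of how much can be lost without such an intervention.

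### Previous results

- Koch and Skutella [12] showed that the price of anarchy is unbounded for the volume delivered by a deadline. This does not bound the makespan ratio from below.
- The best known lower bound on the worst-case ratio $\mathrm{EQ}/\mathrm{OPT}$ was $e/(e-1)$; see Koch [11] and [5].
- Bhaskar, Fleischer and Anshelevich [1] proved the upper bound $e/(e-1)$ when capacities may first be reduced. They obtained $2e/(e-1)$ for the average arrival time under the same condition.
- Correa, Cristi and Oosterwijk [5] proved the bound $e/(e-1)$ when only the inflow rate may be reduced. They conjectured that reducing the inflow rate never decreases $\mathrm{EQ}$. This *monotonicity conjecture* would give $e/(e-1)$ for all instances.
- Monotonicity holds on chains of parallel paths [5] and on a larger class of series-parallel networks (Chen, Deng and Wang [2]).
- Graf, Ritter and Vargas Koch [9] report a recent counterexample to monotonicity, which I know only through their account. They record that bounds on the makespan ratio of unmodified networks are known only for special graph classes.

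Unbounded ratios were known for the maximum travel time [13], for a model with spillback [10], and for instantaneous equilibria [7].

### New results

**Theorem 1.** For every power of two $K\ge32$ there is an acyclic instance with $2^{O(K^2)}$ edges, all of capacity one, such that
$$\mathrm{EQ}\ \ge\ 2^{-19}K\cdot\mathrm{OPT}.$$
The average arrival time in its equilibrium is at least $\mathrm{EQ}/5$.

Thus the $e/(e-1)$ conjecture is false, and the price of anarchy is unbounded for both objectives.

The second result shows that the large size of the examples is necessary when capacities are equal. Let $C$ be the total capacity leaving $s$, let $\nu_{\min}$ be the smallest capacity, and put $\rho=u\cdot\mathrm{OPT}/M\ge1$.

**Theorem 2.** Every instance satisfies
$$\frac{\mathrm{EQ}}{\mathrm{OPT}}\le\frac e{e-1}\min\Big\{1+\ln\rho,\ 2+\ln\frac C{\nu_{\min}}\Big\}.$$

The worst ratio over unit-capacity networks with at most $m$ edges therefore lies between $\Omega(\sqrt{\log m})$ and $O(\log m)$. Theorem 2 is a short extension of the argument of [5]. The main contribution is Theorem 1, whose proof is self-contained.

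**Corollary 3.** In the instances of Theorem 1, each of the following measures alone reduces the equilibrium makespan by a factor $\Omega(K)$:

1. deleting edges;
2. charging time-independent tolls;
3. lowering the inflow rate.

In particular, monotonicity fails by an unbounded factor.

## 2. A certificate for equilibria

We will prescribe when each particle passes each node and then fit a network to these times. The following criterion is a form of the thin-flow conditions of [12, 3].

Index the particles by a parameter $\theta\in[0,T]$. Give each node $v$ a continuous, piecewise linear, strictly increasing *label* $v(\theta)$ with $v(0)=0$. Its derivative $v'$ is the *speed* of $v$. The *gap* of an edge $e=vw$ is
$$g_e(\theta)=w(\theta)-v(\theta)-\tau_e .$$

**Lemma 4.** Let $\varphi(\theta)$ be a nonnegative static $s$–$t$ flow of value $\Phi(\theta)$ in an acyclic network, piecewise constant in $\theta$. Suppose that $s'=\Phi/u$ and that, for every edge $e=vw$ and almost every $\theta$,
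$$\varphi_e\le\nu_ew',\qquad g_e>0\Rightarrow\varphi_e=\nu_ew',\qquad g_e<0\Rightarrow\varphi_e=0.\tag{1}$$
Then the instance with $M=\int_0^T\Phi$ has an equilibrium in which the particle leaving at time $s(\theta)$ arrives at time $t(\theta)$.

*Proof.* For $e=vw$ define $F_e(v(\theta))=\int_0^\theta\varphi_e$, with no inflow after time $v(T)$. Put
$$Y(\theta)=F_e(v(\theta))-\nu_ev(\theta),\qquad J=\nu_eg_e^+-Y,$$
where $g_e^+=\max\{g_e,0\}$. Almost everywhere:

- on $\{g_e>0\}$ we have $J'=0$;
- on $\{g_e=0\}$ we have $v'=w'$, so $J'=\nu_ew'-\varphi_e\ge0$;
- on $\{g_e<0\}$ we have $J'=\nu_ev'\ge0$.

Hence, for $\zeta\le\theta$,
$$Y(\theta)-Y(\zeta)=\nu_eg_e^+(\theta)-\nu_eg_e^+(\zeta)-\big(J(\theta)-J(\zeta)\big)\le\nu_eg_e^+(\theta).$$
Equality holds at the last $\zeta\le\theta$ with $g_e(\zeta)\le0$, which exists because $g_e(0)=-\tau_e\le0$. Thus $q_e(v(\theta))=\nu_eg_e^+(\theta)$.

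A particle entering $e$ at time $v(\theta)$ therefore leaves at time $\max\{v(\theta)+\tau_e,\,w(\theta)\}$. This is at least $w(\theta)$, and it equals $w(\theta)$ when $\varphi_e(\theta)>0$.

It follows that conservation for $\varphi$ gives conservation over time at every inner node. The condition $s'=\Phi/u$ gives inflow rate $u$. Every path in a decomposition of $\varphi(\theta)$ reaches $t$ at time $t(\theta)$. Since exit times are monotone, induction along any path shows that a particle leaving at time $s(\theta)$ cannot arrive earlier. ∎

We will take $t(\theta)=\theta$. In the formal construction, "before", "during" and "after" refer to $\theta$. We use two kinds of edges $e=vw$. For both we *define*
$$\tau_e=w(\omega)-v(\omega),$$
where $\omega$ is the value of $\theta$ at which the edge starts to carry flow.

- A **queue edge opened at $\omega$** carries no flow before $\omega$ and carries $\nu_ew'$ afterwards. It satisfies (1) if its gap is nonpositive before $\omega$ and nonnegative afterwards.
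- A **link used on $[\omega,\bar\omega]$** carries flow only on that interval. It satisfies (1) if $v'=w'$ and $\varphi_e\le\nu_ew'$ on the interval, and its gap is nonpositive elsewhere.

In both cases the gap condition at $\theta=0$ gives $\tau_e\ge0$. The condition before $\omega$ holds whenever $w'\ge v'$ on $[0,\omega]$.

## 3. The construction

### 3.1 The idea

Send a packet of volume $\mu$ along a private *track* whose capacities halve at each of $n$ levels. The edge of capacity $\mu2^j$ stays busy for time $2^{-j}$. Send one such packet every $\delta$ time units, always on a new track.

At each level, the edges of different tracks can be joined into *express paths* along which the busy periods overlap. No individual particle gains by taking such a path. A stream of rate $\mu/\delta$ thus blocks express capacity of order $n\mu/\delta$, all of which a planner could use.

The difficulty is that equilibrium particles reach the sink in their order of departure. Each packet has been spread over a time interval of length about one, so it must be compressed again to length less than $\delta$. A queue that is already present does this, because it delays the front of a packet more than its back. We call such queues *batteries*, and give each track $n$ of them.

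The batteries must be filled by earlier equilibrium flow. This is affordable because the same flow can fill batteries of about $K$ very different capacities in series. Finally, a long queue on the narrowest edge of each track allows its batteries to be filled well before its packet is sent.

### 3.2 Parameters and timetable

Fix a power of two $K\ge32$ and put
$$n=K^2,\quad \Lambda=2^{13},\quad T=(K+8)\Lambda,\quad \delta=2^{3-n},\quad \mu=\frac{K\delta}{\Lambda},\quad \varepsilon=\frac{\delta}{16T},$$
$$G_j=128\min\{2^{\lceil j/2\rceil},\,n\}\qquad(1\le j\le n).$$
These satisfy
$$\sum_{j=1}^n\frac1{G_j}\le\frac3{128},\qquad 2^K\ge128n^2,\qquad n\varepsilon\le\frac1T.\tag{2}$$

There are $K$ **stages**. Stage $\kappa\in\{1,\dots,K\}$ starts at $(\kappa+5)\Lambda$. It has $K$ **bundles**, each consisting of $1/\mu$ **tracks**.

Number all $N=K^2/\mu=K\Lambda/\delta$ tracks stage by stage. The **firing slot** of track $r$ is $[\alpha_r,\alpha_r+\delta]$, where
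$$\alpha_r=7\Lambda+(r-1)\delta .$$
The firing slots of stage $\kappa$ fill $[(\kappa+6)\Lambda,(\kappa+7)\Lambda]$. The last firing slot ends at $T-\Lambda$.

Within a stage, a **unit** is a pair $(i,j)$ of a bundle $i\in\{1,\dots,K\}$ and a **level** $j\in\{1,\dots,n\}$. We partition the units into sequences called **lines**. Each line is assigned to one of $2n-K$ consecutive **charging slots**, the first of which begins at the start of the stage.

- For $1\le k\le K$, slot $k$ has length $\max\{32/K,\ 16G_k2^{-k}\}$. It has $K$ lines, each consisting of one unit $(i,k)$.
- For $K<k\le2n-K$, slot $k$ has length $32/n$. It has one line, consisting of all units $(i,j)$ with $K<j\le n$ and $j+(i-1)K=k$, in order of increasing $i$.

Along a line, the level drops by $K$ at each step. Within a bundle, higher levels have later slots. A slot of length $d$ has at most $nd/32$ lines, and $d\ge32/n\ge\delta$.

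The charging slots of a stage have total length at most
$$32+2048\sum_{k\ge1}2^{-\lfloor k/2\rfloor}+64=6240<\Lambda .$$
So they end before the stage's first firing slot and before the next stage starts.

A unit of level $j$ in a slot of length $d$ satisfies
$$d\ge16G_j2^{-j},\qquad G_jd\ge32.\tag{3}$$
The first inequality holds by definition if $j\le K$, and by (2) if $j>K$. If $G_j=128n$, the second follows from $d\ge32/n$. Otherwise $G_j^2\ge2^{j+14}$, and the second follows from the first.

### 3.3 Combs

A comb admits flow from one set of edges after another, and nearly shuts off each set when its slot ends.

Given successive non-overlapping slots $I_1,\dots,I_p$, create nodes $w_1,\dots,w_p$, and put $w_0=s$ and $w_{p+1}=t$. With $t'=1$, define
$$w_k'=\begin{cases}1&\text{before }I_k,\\ 1/2&\text{during }I_k,\\ \varepsilon\,w_{k+1}'&\text{after }I_k.\end{cases}$$
The comb has the following queue edges.

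- The *spine* edges $w_kw_{k+1}$, for $0\le k\le p$, have capacity $n$ and are opened at $0$.
- The *entry* edges into $w_k$ are opened at the start of $I_k$ and have total capacity $n$. They are specified in §3.6. If the capacities listed there sum to less than $n$, one more entry edge from $s$ makes up the difference.
- One edge $sw_k$ has capacity $n(1/\varepsilon-2)$ and is opened at the end of $I_k$.

The open capacity into $w_k$ is $n$ before $I_k$, $2n$ during $I_k$, and $n/\varepsilon$ afterwards. In all three cases the inflow equals the outflow $nw_{k+1}'$. Also $w_k'\le w_{k+1}'\le1$ for $k\ge1$.

We use two combs: one for the charging slots of all stages, and one for all firing slots.

### 3.4 Flow rates

Consider a line with slot $[\beta,\beta+d]$ and comb node $w$. Its **switch time** is $\sigma=\beta+d/2$. Put
$$X=\frac{32}{d}\,w'\,\mathbf 1_{\theta>\beta}.$$
Then $X=16/d$ during the slot, and $0<X\le n\varepsilon\le1/T$ afterwards.

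For a unit on this line, define
$$\xi=X\ \text{ before }\sigma,\qquad \xi=X\prod_l(1+1/G_l)^{-1}\ \text{ after }\sigma,$$
where $l$ ranges over the levels of this unit and of all later units on the line. By (2), $\frac34X\le\xi\le X$.

Now fix a track. We use the following notation.

- Its firing slot starts at $\alpha$, and the comb node of that slot is $\tilde w$.
- Its stage starts at $\sigma_0$, and $\gamma=1-2/\sigma_0$.
- The level-$j$ unit of its bundle has data $\beta_j,d_j,\sigma_j,\xi_j$.

Thus $\sigma_0<\sigma_1<\dots<\sigma_n<\alpha$. Each stage has one node $c$, with speed $1$ before $\sigma_0$ and $\varepsilon$ afterwards.

Define the *packet rate* $P$, the *charging rates* $A_j$, and the *leak rates* $L_j$ by
$$P=\frac2\delta\,\tilde w'\,\mathbf 1_{\theta>\alpha},\qquad L_0=\gamma c',$$
$$A_j=\xi_j\mathbf 1_{\theta<\sigma_j},\qquad L_j=\frac{\xi_j}{G_j}\mathbf 1_{\theta>\sigma_j}\qquad(1\le j\le n).$$
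Finally, put
$$R_j=P+\sum_{l=j}^nL_l\qquad(0\le j\le n).$$
We have $R_0\ge R_1\ge\dots\ge R_n$. For $j\ge1$, $R_j$ is zero before $\sigma_j$ and positive afterwards.

**Lemma 5.**

- (a) $\int_{\sigma_0}^TR_0\le3/2$.
- (b) Outside the firing slot, $R_0\le1$. During it, $1/\delta\le R_0\le2/\delta$.
- (c) During the charging slot of level $j$, $4R_{j-1}\le\xi_j$.

*Proof.* The rate $P$ equals $1/\delta$ in the firing slot and is at most $2\varepsilon/\delta=1/(8T)$ afterwards. After $\sigma_0$ we have $L_0\le\varepsilon\le1/(8T)$. For $j\ge1$ we have $\int L_j\le(8+1)/G_j$. So the integral in (a) is at most $\frac98+\frac18+\frac{27}{128}<\frac32$.

For (b), note that $R_0=\gamma$ before $\sigma_0$. At any later point, at most one level of the bundle is in its charging slot, and its leak is at most $16/(G_jd_j)\le1/2$ by (3). All other leaks sum to at most $1/(4T)$. Together with the values of $P$, this gives (b).

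During the slot of level $j$ we have $R_{j-1}=L_{j-1}+L_j\le1/T+\xi_j/128$. Since $\xi_j\ge12/d_j\ge12/T$ there, (c) follows. ∎

### 3.5 Nodes and speeds

All labels start at $0$, so it suffices to give the speeds. The speed of $s$ is fixed in §4.1.

There is one global node $f$, with
$$f(\theta)=\max\{\theta/2,\ \theta-3\Lambda\}.$$
Its speed is $1/2$ before $6\Lambda$ and $1$ afterwards.

Each track has its own nodes, which its packet passes in the order
$$z_n,\ z_{n-1},\ \dots,\ z_1,\ b_0,\ a_1,\ b_1,\ \dots,\ a_n,\ b_n .$$
Set $b_0'=R_0$ throughout, and
$$z_j'=f'\ \text{ before }\alpha,\qquad z_j'=2^{-j}R_0\ \text{ after }\alpha .$$

Each unit of level $j$ has two further nodes $y_j$ and $x_j$, shared by the $1/\mu$ tracks of its bundle. For $1\le j\le n$ the speeds are:

| node | before $\beta_j$ | from $\beta_j$ to $\sigma_j$ | after $\sigma_j$ |
|---|---|---|---|
| $y_j$ | $1$ | $2^{-j-1}\xi_j$ | $2^{-j-1}\xi_j$ |
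| $a_j$ | $1$ | $2^{-j-1}\xi_j$ | $2^{-j+1}R_{j-1}$ |
| $b_j$ | $1$ | $2^{-j}\xi_j$ | $2^{-j}R_j$ |
| $x_j$ | $1$ | $G_j2^{-j-1}\xi_j$ | $2^{-j-1}\xi_j$ |

All speeds are positive and piecewise constant.

### 3.6 Edges and flows

Let $\nu_f=2K\sum\gamma$, where the sum is over the $K$ stages. Then $n\le\nu_f\le2n$.

In the table, "queue, $\omega$" means a queue edge opened at $\omega$. The last column gives the flow while the edge is open or used. The flow is zero otherwise.

| no. | edge | capacity | type | flow |
|---|---|---|---|---|
| | *once* | | | |
| 1 | $s\to f$ | $\nu_f$ | queue, $0$ | $\nu_ff'$ |
| 2 | $f\to t$ | $\nu_f$ | link on $[6\Lambda,T]$ | $\nu_f$ minus the flow on all edges 5 |
| | *per stage* | | | |
| 3 | $s\to c$ | $K\gamma(1/\varepsilon-1)$ | queue, $\sigma_0$ | $K\gamma(1-\varepsilon)$ |
| 4 | $c\to t$ | $K\gamma$ | queue, $0$ | $K\gamma$ |
| | *per track* | | | |
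| 5 | $f\to z_n$ | $\mu2^n$ | link on $[0,\alpha]$ | $\mu R_0$ |
| 6 | $s\to z_n$ | $\mu2^n$ | queue, $\alpha$ | $\mu R_0$ |
| 7 | $z_{j+1}\to z_j$, $j<n$ | $\mu2^j$ | always used, $\tau=0$ | $\mu R_0$ |
| 8 | $z_1\to b_0$ | $\mu$ | queue, $0$ | $\mu R_0$ |
| 9 | $b_0\to c$ | $\mu\gamma$ | queue, $0$ | $\mu L_0$ |
| 10 | $b_{j-1}\to a_j$ | $\mu2^{j-1}$ | link on $[\sigma_j,T]$ | $\mu R_j$ |
| 11 | $y_j\to a_j$ | $\mu2^{j+1}$ | link on $[\beta_j,\sigma_j]$ | $\mu A_j$ |
| 12 | $a_j\to b_j$ | $\mu2^j$ | queue, $\beta_j$ | $\mu(A_j+R_j)$ |
| 13 | $b_j\to x_j$ | $\mu2^{j+1}/G_j$ | queue, $\beta_j$ | $\mu(A_j+L_j)$ |
| 14 | $b_n\to\tilde w$ | $2\mu/\delta$ | queue, $\alpha$ | $\mu P$ |
| | *per unit* | | | |
| 15 | $y_j\to x_j$ | $2^{j+1}$ | link on $[\sigma_j,T]$ | $\xi_j$ |
| 16 | $\mathrm{pred}\to y_j$ | $2^{j+1}$ | queue, $\beta_j$ | $\xi_j$ |
| | *per line* | | | |
| 17 | $\mathrm{last}\to w$ | $32/d$ | queue, $\beta$ | $X$ |

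Here $\mathrm{pred}$ is the $x$-node of the preceding unit on the line, or $s$ if there is none. The node $\mathrm{last}$ is the $x$-node of the line's last unit.

The edges 12 are the batteries. Edges 14 and 17 are the entry edges of the combs. Their capacities sum to at most $n$ at each comb node, because $2\mu/\delta=2K/\Lambda$ and a charging slot has at most $nd/32$ lines.

For every queue edge, the listed flow equals its capacity times the speed of its head, as required.

## 4. Verification

### 4.1 Flow conservation

Comb nodes were treated in §3.3. The other inner nodes are as follows.

- **At $f$.** Before $6\Lambda$, every track draws $\mu\gamma$. The total is $\nu_f/2$, which is the inflow. Afterwards the tracks draw at most $N\mu=n\le\nu_f$ by Lemma 5(b), and edge 2 carries the nonnegative remainder.
- **At $c$.** The inflow is $K\gamma c'+K\gamma(1-\varepsilon)\mathbf 1_{\theta>\sigma_0}=K\gamma$.
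- **At $z_j$.** Inflow and outflow are both $\mu R_0$.
- **At $a_j$.** Inflow and outflow are both $\mu(A_j+R_j)$.
- **At $b_j$.** Conservation is the identity $R_j=L_j+R_{j+1}$ for $0\le j<n$, and $R_n=L_n+P$.
- **At $y_j$.** The inflow $\xi_j$ leaves through the $1/\mu$ edges 11 before $\sigma_j$, and through edge 15 afterwards.
- **At $x_j$.** The inflow is $\xi_j$ before $\sigma_j$ and $(1+1/G_j)\xi_j$ afterwards. This equals the rate $\xi$ of the next unit on the line, or $X$ if there is none.

So we have a static $s$–$t$ flow for almost every $\theta$. The sink receives $2n$ from the combs, at most $n$ from the edges 4, and at most $2n$ from edge 2. Hence the flow value satisfies
$$2n\le\Phi\le5n.\tag{4}$$
Set
$$u=\frac{10nT}{\varepsilon\delta},\qquad s'=\frac\Phi u,\qquad M=\int_0^T\Phi .$$
Then $s'\le\varepsilon/2$ and $s(T)\le\varepsilon\delta/2$.

### 4.2 The edge conditions

While a link is used, its two ends have equal speeds. Its flow is at most its capacity times that speed. For edges 2, 11 and 15 this is immediate. For edge 10 it follows from $R_j\le R_{j-1}$, and for edge 5 from $R_0\le1$ and $f'\ge1/2$. It remains to check edge 7 and the signs of all gaps.

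**Edge 7.** Before $\alpha$, the gap is zero and the flow is at most $\mu\le\mu2^jf'$. After $\alpha$, the gap increases and the flow equals $\mu2^jz_j'$. So (1) holds.

**Edges leaving $s$.** Each of these is a queue edge, opened at some $\omega$. Its head has speed at least $\varepsilon/2$ on $[0,\omega+\delta]$:

- For $f$ and $c$ this is clear.
- For comb nodes it holds because every slot has length at least $\delta$ and ends by $T-\Lambda$.
- The node $z_n$ has speed at least $1/2$ before its firing slot, and at least $2^{-n}/\delta=1/8$ during it.
- The node $y_j$ has speed $1$ before its slot, and at least $2^{-n-1}\cdot12/T\ge\varepsilon$ during it.

The gap is therefore nondecreasing on $[0,\omega+\delta]$, and it vanishes at $\omega$. After $\omega+\delta$ it is at least $\varepsilon\delta/2-s(T)\ge0$.

**The other spine edges, and edges 2, 4, 15, 16, 17.** We show that the head is always at least as fast as the tail, which suffices. For the spine and edges 2, 4 and 15 this is immediate.

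For edges 16 and 17 with tail $x_j$, both speeds are $1$ before the slot. From then on, $x_j'\le G_j2^{-j-1}\xi_j$.

- If the line continues, the next unit has level $j-K$ and rate at least $\xi_j$. Its $y$-node has speed at least $2^{K-j-1}\xi_j\ge x_j'$, by (2).
- If the line ends, (3) gives $x_j'\le dX/32=w'$.

**Edge 8.** For $\theta\le\sigma_0$,
$$b_0(\theta)=\gamma\theta\ge\max\{\theta/2,\ \theta-2\}\ge f(\theta)=z_1(\theta).$$
After $\sigma_0$ we have $b_0\ge\sigma_0-2$. Lemma 5(a) and $\alpha\le\sigma_0+2\Lambda$ give
$$z_1\le f(\alpha)+\tfrac34\le\sigma_0-\Lambda+\tfrac34 .$$
So the gap is always nonnegative.

**Edge 9.** The gap increases from $0$ to $(1-\gamma)\sigma_0=2$ on $[0,\sigma_0]$. Afterwards $b_0$ advances by at most $3/2$, so the gap stays nonnegative.

For the remaining edges we need three facts.

- (i) Before $\alpha$, every $b_j$ has speed at most $1$. On $[\beta_j,\sigma_j]$ this follows from (3), and elsewhere from the definitions and Lemma 5(b).
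- (ii) After $\sigma_j$, the label of $a_j$ advances by at most $3\cdot2^{-j}$ in total, and that of $b_j$ by at most $\frac32\cdot2^{-j}$. This is Lemma 5(a).
- (iii) The integral of $\xi_j$ is $8$ over the first half of its slot, and at least $6$ over the second half.

**Edge 10.** We need $a_j'\ge b_{j-1}'$ before $\sigma_j$. Before $\beta_j$ this is (i). On $[\beta_j,\sigma_j]$, Lemma 5(c) gives
$$b_{j-1}'=2^{-j+1}R_{j-1}\le2^{-j-1}\xi_j=a_j' .$$

**Edge 11.** The gap is zero up to $\sigma_j$. In the second half of the slot, $a_j'\le y_j'$ by Lemma 5(c). During that half, $y_j$ advances by at least $3\cdot2^{-j}$, by (iii). By (ii), $a_j$ never overtakes it. So the gap stays nonpositive.

**Edge 12.** The gap is zero up to $\beta_j$ and then increases to $4\cdot2^{-j}$ at $\sigma_j$. By (ii) it stays positive.

**Edge 13.** The gap is zero up to $\beta_j$ and then increases to $(4G_j-8)2^{-j}$ at $\sigma_j$. By (ii) it stays positive.

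**Edge 14.** Before $\alpha$ we have $b_n'\le1=\tilde w'$. In the firing slot, $b_n'\le2^{-n}\cdot2/\delta=1/4<\tilde w'$. During that slot $\tilde w$ advances by $\delta/2=4\cdot2^{-n}$. By (ii), this exceeds the total advance of $b_n$ after $\alpha$. So the gap is nonpositive before $\alpha$ and nonnegative afterwards.

Thus every edge has nonnegative transit time and satisfies (1).

## 5. Express paths and the proof of Theorem 1

Write $z_j^r$ for the node $z_j$ of track $r$. For each $j\in\{1,\dots,n-5\}$ put $h=h_j=2^{n-j-5}$, so that $h\delta=2^{-j}/4$. Add the following edges, each with capacity $\mu2^j$ and zero flow:

- $z_j^r\to z_{j+1}^{r+h}$ with transit time $0$, for $r\le N-h$;
- $s\to z_{j+1}^r$ with transit time $5\Lambda$, for $r\le h$;
- $z_j^r\to t$ with transit time $5\Lambda$, for $r>N-h$.

**Lemma 6.** Every new edge has nonpositive gap on $[0,T]$.

*Proof.* By Lemma 5(a), for every track $r$, level $l$ and parameter $\theta$,
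$$z_l^r(\theta)\le f(\alpha_r)+\tfrac32\,2^{-l}.\tag{5}$$

Consider the edge $z_j^r\to z_{j+1}^{r+h}$. Before $\alpha_r$, both labels equal $f$. During the firing slot of track $r$, the head still equals $f$, while the tail has speed at least $2^{-j}/\delta\ge1$. After that slot, (5) gives
$$z_j^r\ \ge\ f(\alpha_r)+2^{-j}\ =\ f(\alpha_{r+h})+\tfrac32\,2^{-j-1}\ \ge\ z_{j+1}^{r+h}.$$

For $r\le h$, inequality (5) gives $z_{j+1}^r\le4\Lambda+1$. So the new edges from $s$ have negative gap.

For $r>N-h$ we have $\alpha_r\ge T-\Lambda-1$. The difference $\theta-z_j^r(\theta)$ is at most $3\Lambda$ before $\alpha_r$, and at most $T-f(\alpha_r)\le4\Lambda+1$ afterwards. So the new edges into $t$ have negative gap. ∎

**The network is acyclic.** A topological order is:

1. $s$, then $f$;
2. the nodes $z_j^r$, by increasing $r$ and then decreasing $j$;
3. all nodes $b_0$, then all nodes $c$;
4. the units, by slot and then by position on their line, listing within each unit its $y$-node, $a$-nodes, $b$-nodes and $x$-node in that order;
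5. the nodes of each comb in order, then $t$.

**The equilibrium is slow.** Lemma 4 applies to the complete network and gives $\mathrm{EQ}=T$. Flow arrives at $t$ at rate $\Phi$. By (4), the average arrival time is at least
$$\frac{2n\cdot T^2/2}{5nT}=\frac T5 .$$

**The optimum is fast.** Fix $j\le n-5$. The new edges for $j$, together with the edges $z_{j+1}^r\to z_j^r$, form $h$ paths
$$s\to z_{j+1}^r\to z_j^r\to z_{j+1}^{r+h}\to z_j^{r+h}\to\cdots\to t\qquad(1\le r\le h).$$
Each has capacity $\mu2^j$ and transit time $10\Lambda$. All these *express paths*, over all $j$, are edge-disjoint. Their total capacity is
$$W=\sum_{j=1}^{n-5}h_j\,\mu2^j=(n-5)K\,2^{-15}\ \ge\ 2^{-16}Kn ,$$
and $W\le u$.

Split the inflow among the express paths in proportion to their capacities. Queues form only on their first edges, and the makespan is $10\Lambda+M/W$. Since $M\le5nT$,
$$\mathrm{OPT}\le10\Lambda+\frac MW\le\big(10+5\cdot2^{16}\big)\frac TK<2^{19}\,\frac TK .\tag{6}$$

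**Unit capacities.** The network has $O(nN)=2^{O(n)}$ edges, and each capacity is at most $2^{O(n)}$. The numbers $\mu$, $\delta$, $G_j$ and the slot lengths are powers of two with exponents $O(n)$ in absolute value. The number $1/\varepsilon$ is an integer, and $\gamma=1-2/((\kappa+5)\Lambda)$ in stage $\kappa$. So the capacities have a common denominator
$$D=2^{O(n)}(K+5)!=2^{O(n)}.$$

Multiply all capacities and flows, as well as $u$ and $M$, by $D$. Then replace each edge by parallel edges of capacity one, dividing its flow equally among them. The labels, condition (1) and the bound (6) are unaffected. The resulting network has $2^{O(n)}=2^{O(K^2)}$ edges. This proves Theorem 1. ∎

*Remark.* Zero transit times are not essential. Let $\pi$ number the nodes in topological order, with $\pi(s)=0$. Add $\eta(\pi(w)-\pi(v))$ to the transit time of each edge $vw$, for a small $\eta>0$. This shifts all events at each node $v$ by $\eta\pi(v)$, so both makespans increase by the same arbitrarily small amount.

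## 6. The upper bound

The proof follows Correa, Cristi and Oosterwijk [5], who treated the case $V=u$ of the next lemma. The total queue volume also appears in the potential function of Cominetti, Correa and Olver [4].

We use the following standard description of equilibria [12, 3]. For $\theta\in[0,M]$, let $v(\theta)$ be the earliest arrival time at $v$ for a particle leaving $s$ at time $\theta/u$. These labels are nondecreasing and absolutely continuous, and all gaps are nonpositive at $\theta=0$. For almost every $\theta$ there is an acyclic static $s$–$t$ flow $\varphi(\theta)$ of value one that satisfies (1).

**Lemma 7.** Let $\psi\le\nu$ be a nonnegative static $s$–$t$ flow of value $V\in(0,u]$. Put
$$H=\frac{M+\sum_e\tau_e\psi_e}{V},\qquad U=\min\{u,\ eC\}.$$
Then
$$\mathrm{EQ}\le\frac e{e-1}\Big(1+\ln\frac UV\Big)H .$$

*Proof.* Let $Z=\sum_e\nu_eg_e^+$, so $Z(0)=0$. For an edge $e=vw$, the following hold almost everywhere:

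- if $g_e=0$, then $v'=w'$;
- if $g_e>0$ and $\varphi_e=0$, then $w'=0$;
- if $\varphi_e>0$, then $v'>0$ and $w'>0$, by (1), conservation, and $s'=1/u$.

Therefore
$$Z'\le\sum_{e=vw:\ \varphi_e>0}\varphi_e\Big(1-\frac{v'}{w'}\Big)\le\sum_{e=vw:\ \varphi_e>0}\varphi_e\ln\frac{w'}{v'}=\ln(u\,t').$$

Alternatively, bound the terms of the first sum that belong to edges leaving $s$ by $\varphi_e$, and use the logarithm only for the others. Since $w'\ge\varphi_e/\nu_e$, concavity of the logarithm gives
$$Z'\le1+\ln t'+\sum_{e=sw:\ \varphi_e>0}\varphi_e\ln\frac{\nu_e}{\varphi_e}\le\ln(eC\,t').$$
So $Z'\le\ln(Ut')$, and Jensen's inequality yields $Z(M)\le M\ln(U\cdot\mathrm{EQ}/M)$.

Summing the final label differences along $\psi$ gives
$$V\Big(\mathrm{EQ}-\frac Mu\Big)=\sum_e\psi_e\big(\tau_e+g_e(M)\big)\le\sum_e\psi_e\tau_e+Z(M).$$
Put $a=M/V\le H$. Using $V\le U\le u$ and $\ln x\le x/e$, we get
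$$\mathrm{EQ}\le H+a\ln\frac UV+a\ln\frac{\mathrm{EQ}}a\le\Big(1+\ln\frac UV\Big)H+\frac{\mathrm{EQ}}e .$$
Rearranging proves the lemma. ∎

**Proof of Theorem 2.** The theorem of Ford and Fulkerson [6] states that the largest volume deliverable by time $\vartheta$, even with waiting allowed, is the maximum of $V\vartheta-\sum_e\tau_e\psi_e$ over feasible static flows $\psi$, where $V$ is the value of $\psi$. Apply it at $\vartheta=\mathrm{OPT}$, with an extra edge of capacity $u$ and transit time $0$ in front of $s$. This gives a flow $\psi$ with $V\le u$ and $H\le\mathrm{OPT}$.

Since $V\ge M/\mathrm{OPT}$, we have $U/V\le\rho$. Lemma 7 gives the first bound.

For the second bound we may assume $V\ge\min\{u,\nu_{\min}\}$. Otherwise, replace $\psi$ by a flow of that value on a shortest path, which does not increase $H$. Then $U/V\le eC/\nu_{\min}$, and Lemma 7 applies again. ∎

**Proof of Corollary 3.** We argue before the conversion to unit capacities, which does not affect any of the times.

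1. Delete all edges outside the express paths. Every remaining $s$–$t$ path has transit time $10\Lambda$. In the proportional routing of §5, all first edges have the same waiting time and no other edge has a queue. This routing is therefore an equilibrium, and its makespan is bounded by (6).
2. Keep all edges, and charge a constant toll exceeding $10\Lambda+M/W$, measured in time units, on every edge outside the express paths. The same routing is an equilibrium for travel time plus tolls.
3. Keep all edges, and lower the inflow rate to $W$. Apply Lemma 7 to the static flow that saturates the express paths. Then $U=V=W$, so the equilibrium makespan is at most $\frac e{e-1}(10\Lambda+M/W)=O(T/K)$. ∎

## 7. What remains open

Our instances have $\rho\le u/(2n)=2^{O(K^2)}$. So the worst ratio also lies between $\Omega(\sqrt{\log\rho})$ and $O(\log\rho)$ as the allowed value of $\rho$ grows. The exact growth rate remains open, both in $\rho$ and in the number of unit-capacity edges. We have not tried to optimize constants, and a small instance with ratio above $e/(e-1)$ would be of interest.
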